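\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\def\F{\mathbb F}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\A{\mathbb A}
\def\M{\mathcal M}
\def\CL{\mathcal L}
\def\kk{\mathbf k}
\def\xx{\mathbf x}
\def\eps{\varepsilon}
\def\Sym{\mathfrak S}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Square-root cancellation in the Chowla conjecture]{On square-root cancellation in the Chowla conjecture over function fields}
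\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for any $d\ge1$ and $\eps>0$, any fixed finite field $\F_q$ whose characteristic is large in terms of $d$ and $\eps$, and any separable polynomial $P\in\F_q[t][x]$ of degree $d$, the M\"obius function satisfies
\[\sum_{f\ \mathrm{monic},\ \deg f=n}\mu(P(f))\ll q^{(1/2+\eps)n}\qquad(n\to\infty).\]
The same bound holds for correlations of $d$ shifts of $\mu$, and there is a version for short intervals and progressions. Up to the $\eps$, this is the cancellation predicted by random multiplicative functions.\\
We further show that the prime values of $P$, and prime tuples, are evenly distributed among short intervals, with an error term of nearly square-root size. Both results rest on vanishing theorems in \'etale cohomology, which we prove by non-archimedean methods.
\end{abstract}

\maketitle

\section{Introduction}
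Chowla's conjecture \cite{Chowla} asserts that $\sum_{n\le x}\mu(P(n))=o(x)$ for every nonconstant integer polynomial $P$. Much more should be true. Klurman, Shkredov and Xu \cite{KSX} replaced $\mu$ by a Steinhaus random multiplicative function and proved that, if $P$ has two distinct roots, the sum is asymptotically Gaussian with variance $x$. They proposed that for nonlinear $P$ the M\"obius sums themselves have largest fluctuations of order $\sqrt{x\log\log x}$ (see \cite{Shala} for later work on the model). Over the integers such bounds are far out of reach. The estimate $O(x^{1/2+\eps})$ for $P(n)=n$ is the Riemann hypothesis, and the recent proof of the two-point Chowla conjecture \cite{OAI} saves a power of $\log x$.

In this paper we prove the predicted square-root cancellation, up to an $\eps$ in the exponent, for the M\"obius function of $\F_q[t]$. The field is fixed and the degree grows, which is the regime that corresponds to $x\to\infty$.

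Throughout, $q$ is a power of an odd prime $p$, and $\M_n$ is the set of monic polynomials of degree $n$ in $\F_q[t]$. We let $P\in\F_q[t,x]$ have degree $d\ge1$ in $x$ and degree at most $e$ in $t$, and we write $P(f)=P(t,f(t))$. Its leading coefficient and discriminant with respect to $x$ are denoted by $c,\delta\in\F_q[t]$. We always assume that $P$ is \emph{separable}, that is, $\delta\ne0$. Without this assumption there need not be any cancellation, as Conrad, Conrad and Gross \cite{CCG} discovered. We also fix a factorization $P=P_1\cdots P_r$ in $\F_q[t,x]$ into factors of positive degree in $x$, where $r=1$ is allowed.

\subsection{Chowla sums.}
When $n$ is fixed and $q\to\infty$, a bounded power of $q$ is saved in the works of Carmon and Rudnick \cite{CR}, Entin \cite{Entin}, and Gorodetsky and Sawin \cite{GS}. For fixed $q$, the breakthrough is due to Sawin and Shusterman \cite{SS1,SS2}. They proved Chowla's conjecture for every separable $P$, provided that $q$ exceeds a constant multiple of $d^2p^2$. Their bound has the form $q^{(1-\eta)n}$, where $\eta$ approaches $1/(2p)$ as $q$ grows. Two-point correlations are also studied in \cite{KMT,GWX}. Cancellation close to the square root is known for linear problems: Sawin obtained it for factorization functions in short intervals, in large characteristic \cite{Sa1}, and in progressions to squarefree moduli \cite{Sa2}.

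Our first result covers polynomials of every degree.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1/2$ and suppose that
\begin{equation}\label{eq:field}
p>2d/\eps\qquad\text{and}\qquad q\ge(25d)^{16d/\eps}.
\end{equation}
Then for every separable $P=P_1\cdots P_r$ of degree $d$ and every $n$,
\[\sum_{f\in\M_n}\mu(P_1(f))\cdots\mu(P_r(f))\ll_{P,q}q^{(1/2+\eps)n}.\]
\end{theorem}

Examples include $\mu(f^3+tf+1)$, and $\mu(f+h_1)\cdots\mu(f+h_d)$ for any distinct $h_j\in\F_q[t]$. Condition \eqref{eq:field} holds for all large prime fields, which the hypotheses of \cite{SS1,SS2} exclude. We deduce Theorem \ref{thm:main} from an explicit bound that is uniform in short intervals and in progressions.

\begin{theorem}\label{thm:uniform}
Suppose that $p>d$. Let $f_0,Q\in\F_q[t]$ be nonzero and coprime in the sense that $\gcd(Q,P(f_0))=1$. Suppose that $m=\deg f_0>e$ and $0\le n\le m-\deg Q$. Then
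\[\Big|\sum_{\deg h<n}\ \prod_{j=1}^r\mu\big(P_j(f_0+Qh)\big)\Big|\le(25d)^{8(dm+e)}\,q^{\frac n2+\frac{dm+e}{p}+3d^2e+2}.\]
Under \eqref{eq:field}, the right-hand side is $O_{P,q}(q^{n/2+\eps m})$.
\end{theorem}

The exponent $n/2$ cannot be lowered. In intervals whose length is a small power of $q^m$, the sums have the variance of the random model.

\begin{corollary}\label{cor:variance}
Let $P$ be irreducible over $\F_q(t)$, and let $p>16d$ and $q\ge(50d)^{128d}$. Then, uniformly for $n\le m/(100d^3)$,
\[\frac1{q^n}\sum_{f\in\M_m}\Big|\sum_{\deg h<n}\mu(P(f+h))\Big|^2=\sum_{f\in\M_m}\mu^2(P(f))+O_{P,q}(q^{0.9m}).\]
\end{corollary}

The main term is $\gg q^m$ unless the values of $P$ have a fixed square factor, by the work of Ramsay \cite{Ramsay} and Poonen \cite{Poonen}.

\subsection{Prime values.}
For $f_0\in\M_m$ and $0\le n\le m$, let $\pi_P(f_0,n)$ be the number of $f$ with $\deg(f-f_0)<n$ such that $P_1(f),\dots,P_r(f)$ are all irreducible. Write $\pi_P(m)=\pi_P(t^m,m)$ for the count over $\M_m$. For $P=x(x+g)$ with $g\neq0$, Sawin and Shusterman \cite[Theorem 1.1]{SS1} proved that $\pi_P(m)\sim\mathfrak S_q(g)q^m/m^2$ when $q>685090p^2$, where $\mathfrak S_q(g)$ is the Hardy--Littlewood singular series. We can localize this to every short interval.

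\begin{corollary}\label{cor:twin}
Let $P=x(x+g)$ with $g\ne0$. Assume \eqref{eq:field} with $d=2$, and let $q>685090p^2$. Then $\pi_P(f_0,n)\sim\mathfrak S_q(g)q^n/m^2$ as $m\to\infty$, uniformly for $f_0\in\M_m$ and $3\eps m\le n\le m$.
\end{corollary}

This comes from an equidistribution theorem that holds for all separable polynomials, whether or not $\pi_P(m)$ can be evaluated.

\begin{theorem}\label{thm:primes}
Assume \eqref{eq:field}. Then for all $m\ge1$, $f_0\in\M_m$ and $0\le n\le m$,
\[\pi_P(f_0,n)=q^{n-m}\pi_P(m)+O_{P,q}\big(m\,q^{n/2+\eps m}\big).\]
\end{theorem}

\subsection{Outline of the proofs.}
We first fix the behaviour of $f$ at the bad primes. Let $\kk=\overline{\F}_q$. Given nonzero $f_0,Q,B\in\kk[t]$ and $n\ge0$, let $S$ be the set of roots of $Q$ and put
\[F(t,x)=P(t,f_0+Qx)/B.\]
We call $(f_0,Q,B,n)$ an \emph{admissible family} if
\begin{enumerate}
\item[(A1)] $\deg f_0>e$ and $\deg f_0\ge n+\deg Q$;
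\item[(A2)] every root of $c\,\delta B$ lies in $S$;
\item[(A3)] $F\in\kk[t,x]$, and $F(s,x)$ is a nonzero constant for each $s\in S$.
\end{enumerate}
By (A1), the polynomials $G_h=F(t,h)$ with $\deg h<n$ have a common degree $N\ge dn$ and a common leading coefficient. We scale $B$ to make them monic. The symmetric group $\Sym_N$ acts on the smooth affine variety
\[X=\Big\{(h,a_1,\dots,a_N):\ \deg h<n,\ \ G_h=\prod_{i}(t-a_i),\ \ a_i\text{ distinct}\Big\},\]
which has dimension $n$ if it is nonempty. The sum of $\mu(G_h)$ is governed by the part of the cohomology of $X$ on which $\Sym_N$ acts by the sign character. Square-root cancellation corresponds to vanishing above degree $n$, and our key result comes close to this. Fix a prime $\ell>N$ with $\ell\equiv1\pmod p$.

\begin{proposition}\label{prop:vanishing}
Suppose that $p>d$. For an admissible family put $\vartheta=2d^2e+2+\deg B-|S|$. Then
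\[H^i_c(X,\F_\ell)^{\sgn}=0\qquad\text{for }\ i>n+\frac{2N}{p}+1+\max(0,\vartheta).\]
\end{proposition}

The usual route to such a statement is to compactify and to show that the singular locus is small, as in \cite{Sa1,SS1}. For $d\ge2$ it is large, since $G_h$ degenerates to a multiple of a $d$-th power as $h\to\infty$. We work instead on the Berkovich space of $X$, and sort its points by the mutual distances of the roots $a_i$. The idea of computing cohomology from such a decomposition goes back to Berkovich \cite{Ber93,Ber94}; see also \cite{HL}.

There are three steps. The first is a transversality theorem, proved by a maximum principle on the tree of roots together with a count of zeros in the style of the Mason--Stothers theorem. It shows that a tight cluster of roots can be rearranged freely. Such clusters then contribute nothing, for the same reason that $\sum_{f\in\M_k}\mu(f)=0$ when $k\ge2$.

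In the second step we show that if there is no tight cluster, then the discriminant of $G_h$ is larger than the height of $G_h$. This inequality defines a Zariski open subset of an affinoid, which has no cohomology above degree $n$.

The third step allows $p$ to stay fixed. Transversality can fail when the size of a cluster is divisible by $p$, and we make no attempt to analyse those clusters. We show that the failure is bounded by a power of their tightness, and then that each of them costs one cohomological degree. At most $2N/p$ of them can coexist. A loss of the same shape occurs in \cite{Sa1}.

\subsection{Organization of the paper and future work.}
In Section \ref{sec:sums} we deduce the results on Chowla sums from Proposition \ref{prop:vanishing}. Section \ref{sec:trans} contains the transversality theorem, and Section \ref{sec:vanishing} the proof of the proposition. Prime values are treated in Section \ref{sec:primes}. Two questions are left open. We do not reach the exponent $1/2+\eps$ in small characteristic. Also, Theorem \ref{thm:primes} does not evaluate $\pi_P(m)$, so it falls short of the Bateman--Horn conjecture with a square-root error term.

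\section{Proofs of Theorems \ref{thm:main} and \ref{thm:uniform}}\label{sec:sums}
Since $q$ is fixed, we need the number of Frobenius eigenvalues to be at most exponential in $N$. We obtain this from the following result of Bombieri \cite{Bombieri}; see also \cite[Theorem 12]{Katz}. Let $\psi$ be a nontrivial additive character of $\F_p$, extended to all finite extensions by the trace, and let $\chi$ denote the quadratic character.

\begin{lemma}[Bombieri]\label{lem:bombieri}
Let $Y\subset\A^a$ be defined over $\F_q$ by $b$ equations and let $\varphi$ be a polynomial, all of degree at most $D$. Then the sequence $\nu\mapsto\sum_{y\in Y(\F_{q^\nu})}\psi(\varphi(y))$ is a sum of at most $(4D+9)^{a+b}$ sequences of the form $\pm z^\nu$.
\end{lemma}

Consider an admissible family defined over $\F_q$, with $n\ge1$. Let $h_{n-1}$ be the coefficient of $t^{n-1}$ in $h$. For $0\le j\le N$ and $\lambda\in\F_q$ put
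\[T(j,\lambda)=\sum_{\deg h<n}\mu^2(G_h)\,\psi(\lambda h_{n-1})\sum_{C\in\M_j,\ C\mid G_h}\mu(C).\]
Let $\CL_\lambda$ be the Artin--Schreier sheaf $\CL_\psi(\lambda h_{n-1})$ on $X$ with coefficients in $\F_\ell$.

\begin{lemma}\label{lem:bound}
Suppose that the $(\sgn\boxtimes1)$-isotypic part of $H^i_c(X,\CL_\lambda)$ under $\Sym_j\times\Sym_{N-j}$ vanishes for $i>i_0$. Then $|T(j,\lambda)|\le(25d)^{8N}q^{i_0/2}$.
\end{lemma}

\begin{proof}
Let $T_\nu$ be the same sum over $\F_{q^\nu}$. The quotient of $X$ by $\Sym_j\times\Sym_{N-j}$ parametrizes the factorizations $G_h=CC^*$ with $G_h$ squarefree and $C$ monic of degree $j$. Pellet's formula states that $\mu(C)=(-1)^j\chi(\disc C)$, and $\chi(\disc C)$ is the sign of Frobenius on the roots of $C$. Hence $(-1)^jT_\nu$ is the alternating trace of the $\nu$-th power of Frobenius on the corresponding part of the $\ell$-adic cohomology. Vanishing modulo $\ell$ implies $\ell$-adic vanishing. By Deligne's theorem \cite{Deligne}, $T_\nu$ is therefore a finite sum of terms $\pm z^\nu$ with $|z|\le q^{i_0/2}$. After cancelling opposite terms such a representation is unique, so it remains to bound its length.

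The B\'ezout form $\mathcal B_C(y)$ is the quadratic form in $j$ variables whose matrix consists of the coefficients of $(C(t)C'(u)-C(u)C'(t))/(t-u)$. Its determinant is $\pm\disc C$, with a sign depending only on $j$. If $C$ is squarefree, then $\sum_y\psi(\mathcal B_C(y))$ equals $\chi(\pm\disc C)$ times the $j$-th power of the quadratic Gauss sum. Moreover, $G_h$ is squarefree exactly when $uG_h'+vG_h=1$ has a solution with $\deg u<N$ and $\deg v<N-1$, and the solution is then unique. By the Hasse--Davenport relation there is $z_0\ne0$ such that
\[T_\nu=z_0^{\nu}\sum_{\substack{h,C,C^*,u,v,y\\ G_h=CC^*,\ uG_h'+vG_h=1}}\psi\big(\lambda h_{n-1}+\mathcal B_C(y)\big).\]
There are at most $5N$ variables and $3N$ equations, and all degrees are at most $d+3$. Lemma \ref{lem:bombieri} bounds the length by $(4d+21)^{8N}\le(25d)^{8N}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:uniform} assuming Proposition \ref{prop:vanishing}]
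Let $R$ be the product of the primes that divide $c\,\delta$ but not $Q$, so that $\deg R\le(2d-1)e$. If $n\le2\deg R$, the trivial bound suffices. Otherwise we split the sum according to $h\bmod R^2$. This gives $q^{2\deg R}$ sums over $f=f_1+QR^2h$ with $\deg h<n'=n-2\deg R$.

In each sum $P_j(f)\equiv P_j(f_1)\pmod{QR^2}$. If some $P_j(f_1)$ is divisible by the square of a prime factor of $R$, the sum vanishes. If not, put $B_j=\gcd(R,P_j(f_1))$ and $B=\prod_jB_j$. The polynomials $P_j(f)/B_j$ are coprime to $QR$. They are also pairwise coprime, because the resultant of $P_i$ and $P_j$ divides $\delta$. Therefore $\prod_j\mu(P_j(f))=\pm\mu(P(f)/B)$ with a fixed sign.

The family $(f_1,QR^2,B,n')$ is admissible, with $N\le dm+e$ and $\deg B\le2d^2e$, so $\vartheta\le4d^2e+2$. Our sum is $\pm T(N,0)$. By Proposition \ref{prop:vanishing} and Lemma \ref{lem:bound}, its absolute value is at most
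\[(25d)^{8N}q^{n'/2+N/p+2d^2e+2}.\]
Summing over the classes and using $\deg R\le d^2e$ gives Theorem \ref{thm:uniform}. Under \eqref{eq:field} we have, for any $M\ge0$,
\begin{equation}\label{eq:loss}
(25d)^{8M}q^{M/p}\le q^{\eps M/d}.
\end{equation}
This gives the last assertion of that theorem. Theorem \ref{thm:main} is the case $f_0=t^n$, $Q=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:variance}]
The left-hand side equals
\[\sum_{\deg h<n}\ \sum_{f\in\M_m}\mu(P(f))\mu(P(f+h)),\]
and $h=0$ gives the main term. For $h\neq0$, the sums of the roots of $P(t,x)$ and $P(t,x+h)$ differ by $dh\ne0$. These irreducible polynomials are therefore coprime, and their product is separable. It has degree $2d$ in $x$ and degree at most $e'=2e+dn$ in $t$. We apply Theorem \ref{thm:uniform}, and \eqref{eq:loss} with $(2d,1/4)$ in place of $(d,\eps)$. For large $m$, the terms with $h\ne0$ contribute at most
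\[q^{\,n+m/2+(2dm+e')/(8d)+12d^2e'+2}\ll q^{3m/4+14d^3n}\le q^{0.9m}.\qedhere\]
\end{proof}

\section{Clusters of roots and transversality}\label{sec:trans}
In this section $p>d$, and we fix an admissible family with $n\ge1$ and $|S|\ge2$. By a \emph{valued field} we mean a complete, algebraically closed, non-archimedean field $K\supset\kk$ with $|K^\times|=\R_{>0}$. Its absolute value is trivial on $\kk$.

Fix a point $\xx=(h,a_1,\dots,a_N)\in X(K)$. We write $G=G_h$ and call the $a_i$ the \emph{roots}. By (A3),
\begin{equation}\label{eq:product}
\prod_i|a_i-s|=|G(s)|=1\qquad(s\in S).
\end{equation}
Put $\Omega=\{a_1,\dots,a_N\}\cup S$ and $\langle a\rangle=\max(1,|a|)$. For a nonempty set $J$ of roots, let $\sep(J)=\dist(J,\Omega\setminus J)$ and $\sigma_J=\diam(J)/\sep(J)$. We measure $\xx$ by the two quantities
\[H=\prod_i\langle a_i\rangle,\qquad\qquad\sigma=\min\Big(1,\ \min_{p\,\mid\,|J|}\sigma_J\Big).\]

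\subsection*{The tree.}
A \emph{node} is a closed disc $w=\{|t-b|\le|b-b^*|\}$ with $b\ne b^*$ in $\Omega$. We denote its radius by $r_w$. Its \emph{branches} are the open discs of radius $r_w$ in $w$ that meet $\Omega$. Its \emph{parent} is the smallest node strictly containing it, if there is one. A node or branch is \emph{inner} if it misses $S$, and \emph{outer} otherwise.

The closed unit disc is an outer node. Every other outer node has exactly one outer branch and at least one inner branch. A set $J$ of two or more roots has $\sigma_J<1$ exactly when it is the set of roots in an inner node.

For a function $u$ meromorphic on a closed disc $w$, we write $|u|_w$ for the Gauss norm and $\ord_wu$ for the number of zeros minus the number of poles. For an open disc $D$ we define $\ord_Du$ likewise, and $|u|_D$ as the limit over the closed discs exhausting $D$. All our functions are algebraic, so these numbers are finite when $u\neq0$.

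Recall that $\log|u|_{\{|t-b|\le\rho\}}$ is a piecewise linear function of $\log\rho$. Its left and right slopes are the orders of $u$ on the open and closed discs of radius $\rho$. In particular it is convex across an annulus without poles. If $D$ has radius $\rho$, the Laurent expansion near its boundary shows that the sum of the residues in $D$ satisfies
\begin{equation}\label{eq:res}
|\Res_Du|\le\rho\,|u|_D,\qquad\text{with equality if }\ord_Du=-1.
\end{equation}

\subsection*{Colours.}
The maximal open discs that miss $S$ have the form $\{|t-a|<\dist(a,S)\}$. On such a disc
\[F(t,x)=F_d(t)\prod_\alpha(x-\alpha(t))\]
with $d$ analytic functions $\alpha$, which we call the \emph{colours}. If $\dist(a,S)=1$, this follows from Hensel's lemma and (A2), and then $|\alpha|\le1$. Otherwise it follows from the Puiseux expansions at a point of $S$ or at infinity, which exist because $p>d$. In that case
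\begin{equation}\label{eq:puiseux}
\alpha=b\,(t-s)^{\kappa}(1+u),\qquad b\in\kk^\times,\quad\sup|u|<1,
\end{equation}
where $s\in S$ is a nearest point to $a$, and $\kappa$ is rational with denominator at most $d$. If $|a-s|<1$, then $\kappa<0$ by (A3). If $|a|>1$, then $\kappa\ge n$ by (A1), since the roots of $P$ have degree at most $e$ at infinity.

By (A2), neither $F_d$ nor the difference of two distinct colours has a zero on the disc. Their absolute values are therefore constant. Each root $a_i$ is a simple zero of $h-\alpha$ for exactly one colour. We call this the colour of $a_i$ and denote it by $\alpha_i$.

For a node $w$ put $\gamma_w=\min_\alpha|h-\alpha|_D$, where $D\subset w$ is any open disc of radius $r_w$ that misses $S$. Write $F(t,h+y)=\sum_jG^{[j]}(t)y^j$. The Newton polygon in $y$ gives a formula that is independent of $D$, namely
\begin{equation}\label{eq:gamma}
\gamma_w=\min_{j\ge1,\ G^{[j]}\ne0}\big(|G|_w/|G^{[j]}|_w\big)^{1/j}.
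\end{equation}

\begin{lemma}\label{lem:colours}
Suppose that $H>1$, and let $w$ be a node.
\begin{enumerate}
\item If $w$ is inner, the colours $\alpha,\alpha^*$ of any two roots in $w$ satisfy $|h-\alpha|_w=\gamma_w$ and $|\alpha-\alpha^*|\le\gamma_w$.
\item If $w$ is outer, then $\gamma_w=|h|_w$. The colour $\alpha$ of a root in an inner branch $D$ of $w$ satisfies $|\alpha|_D\le|h-\alpha|_D=\gamma_w$.
\item For an inner branch $D$, the number $k_D=\ord_D(h-\alpha)$ is the same for the colours $\alpha$ of all the roots in $D$. In particular it divides the number of these roots.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v$ be a closed disc that misses $S$. If $|h-\alpha|_v>|h-\alpha^*|_v$, then $h-\alpha$ differs from the unit $\alpha^*-\alpha$ by a smaller function, so it has no zero in $v$. Thus the colours of all the roots in $v$ minimize $|h-\alpha|_v$. Taking $v=w$ gives (1). Letting $v$ exhaust $D$ and comparing slopes gives (3).

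If $w$ is the unit disc, then $|G|_w=H>1$ forces $|h|_w>1\ge|\alpha|$, and (2) follows. For any other outer node, the exponent in \eqref{eq:puiseux} lies outside $[0,n-1]$. The leading term of a colour therefore cannot cancel against $h$, and $|h-\alpha|_D=\max(|h|_w,|\alpha|_D)$ for every colour. If $\alpha$ is the colour of a root $a\in D$, then $|\alpha|_D=|h(a)|\le|h|_w$. This proves (2).
\end{proof}

For each inner branch $D$, choose a root in $D$ and let $\alpha_D$ be its colour. If $D$ is a branch of an outer node $w$, put $\beta_D=\alpha_D$. If $D$ is a branch of an inner node $w$, put $\beta_D=\alpha_D-\alpha_{D^+}$, where $D^+$ is the branch of the parent that contains $w$. When $H>1$ we have
\begin{equation}\label{eq:telescope}
\alpha_i=\sum_{D\ni a_i}\beta_D,\qquad\qquad|\beta_D|\le\gamma_w,
\end{equation}
where the sum is over inner branches. The bound holds on the whole maximal disc that contains $D$ and misses $S$.

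\subsection*{Transversality.}
Let $W\in K[t]$ have degree at most $N-n$. We attach to it the linear form
\[\Lambda_W(\xi)=\sum_i\frac{W(a_i)\,\xi_i}{F_x(a_i,h(a_i))}=\sum_i\xi_i\Res_{a_i}\Big((h-\alpha_i)'\,\frac WG\Big)\qquad(\xi\in K^N)\]
and the two norms
\[\|W\|=\max_{w}\ r_w\gamma_w|W/G|_w,\qquad\quad\|W\|^*=\max_{J}\ \sep(J)\,|\Lambda_W(1_J)|.\]
Here $w$ runs over the nodes and $J$ over the nonempty sets of roots. As Lemma \ref{lem:equations} will show, $\|W\|$ bounds the size of an equation of $X$, while $\|W\|^*$ measures its derivative.

\begin{theorem}\label{thm:trans}
There is an integer $L\ge1$, depending only on the family, with the following property. If $H>\sigma^{-L}$, then $\|W\|^*\ge\sigma^L\|W\|$ for all $W$ of degree at most $N-n$.
\end{theorem}

\begin{proof}
We first treat the case $\sigma=1$, $H>1$. Then $p\nmid k_D$ for every inner branch $D$, by Lemma \ref{lem:colours}(3). Suppose that $\|W\|^*<\|W\|$. Put $\omega=W/G$ and $\phi(v)=r_v\gamma_v|\omega|_v$. Choose a node $w$ with $\phi(w)=\|W\|$ that is minimal under inclusion.

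\smallskip
{\it Step 1: the poles of $\omega$ in the branches of $w$.} We claim that
\begin{equation}\label{eq:poles}
\ord_D\omega\ge1-k_D\quad(D\text{ inner}),\qquad\quad\ord_D(h\omega)\ge0\quad(D\text{ outer}).
\end{equation}
Put $g=h-\alpha_D$ if $D$ is inner, and $g=h$ if $D$ is outer. Suppose that $D$ contains a node, and let $v$ be the largest one. The annulus $D\setminus v$ contains no root, so $\log(\rho|g\omega|)$ is convex in $\log\rho$ across it. By Lemma \ref{lem:colours}, its values at the two ends are $\log\phi(v)<\log\phi(w)$. Its final slope $1+\ord_D(g\omega)$ is therefore positive, which gives $\ord_D(g\omega)\ge0$. If $D$ contains no node, then $g\omega$ has no pole in $D$, and the same inequality holds. This proves the claim for outer branches.

For inner $D$ it remains to exclude $\ord_D\omega=-k_D$. Since $p\nmid k_D$, we have $\ord_Dg'=k_D-1$ and $|g'|_D=\gamma_w/r_w$. So in that case \eqref{eq:res} gives $r_w|\Res_D(g'\omega)|=\phi(w)$. Let $J$ be the set of roots in $D$, so that $\sep(J)=r_w$. By \eqref{eq:telescope},
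\[\Lambda_W(1_J)=\Res_D(g'\omega)-\sum_{D_1\subsetneq D}\Res_{D_1}(\beta_{D_1}'\omega),\]
where $D_1$ runs over the branches of the nodes $v\subset D$. Cauchy's estimate on $D$ gives $|\beta'_{D_1}|\le\gamma_v/r_w$. Hence $r_w|\Res_{D_1}(\beta'_{D_1}\omega)|\le\phi(v)<\phi(w)$. It follows that $\sep(J)|\Lambda_W(1_J)|=\|W\|$, contrary to our assumption. This proves \eqref{eq:poles}.

\smallskip
{\it Step 2: counting zeros.} Now put $g=h$ if $w$ is outer. If $w$ is inner, put $g=h-\alpha$, where $\alpha$ is the colour of some root in $w$. We claim that
\begin{equation}\label{eq:order}
\ord_w(g\omega)\ge0.
\end{equation}
All poles of $\omega$ in $w$ lie in branches. If $w$ is the unit disc, then $k_D=\ord_Dh$ for each inner branch, and \eqref{eq:order} follows at once from \eqref{eq:poles}.

Otherwise, choose an affine coordinate $z$ that maps $w$ onto the unit disc. If $w$ is outer, take $z=0$ at a point of $S$. We divide functions by a constant of absolute value $\gamma_w$, and denote reduction to the residue field by a tilde. Then $\tilde g$ is a polynomial of degree $\ord_wg$, and the branches $D$ reduce to distinct points $z_D$. On an inner branch write $h-\alpha_D=g-u_D$. The power series $\tilde g-\tilde u_D$ vanishes to order exactly $k_D$ at $z_D$.

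If $w$ is inner, each $\tilde u_D$ is constant. Hence $\tilde g'$ vanishes to order exactly $k_D-1$ at $z_D$. In particular $\tilde g'\ne0$, so $\sum_D(k_D-1)\le\deg\tilde g$. Together with \eqref{eq:poles}, this gives \eqref{eq:order}.

If $w$ is outer, then by \eqref{eq:puiseux} each nonzero $\tilde u_D$ is a multiple of $z^\kappa$, where $r_w^\kappa=\gamma_w$. As $r_w\ne1$, the exponent is the same for all such $D$. If every $\tilde u_D$ is zero, take $\kappa=0$. The operator $z\,d/dz-\kappa$ kills every $\tilde u_D$. So the polynomial $z\tilde g'-\kappa\tilde g$ vanishes to order exactly $k_D-1$ at each $z_D\neq0$, and in particular it is nonzero. It vanishes to order at least $\ord_{D_0}h$ at $z=0$, where $D_0$ is the outer branch. Thus
\[\ord_{D_0}h+\sum_{D\ \mathrm{inner}}(k_D-1)\le\ord_wh,\]
and \eqref{eq:order} again follows from \eqref{eq:poles}.

If $w$ has a parent $w^+$, then $\log(\rho|g\omega|)$ is convex between $w$ and $w^+$, and its initial slope is at least $1$ by \eqref{eq:order}. Hence $\phi(w^+)>\phi(w)$, which is impossible. If $w$ has no parent, it contains every root, so
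\[\ord_w(h\omega)\le(n-1)+(N-n)-N<0.\]
This contradicts \eqref{eq:order}, and the case $\sigma=1$ is proved.

\smallskip
{\it Step 3: the general case.} We use a theorem of Bieri and Groves \cite{BG}. If $u_1,\dots,u_M$ are units on an affine variety $Y$ over $\kk$, then the vectors $(\log|u_j(y)|)_j$, for all valued fields $K$ and all $y\in Y(K)$, form a finite union of closed polyhedral cones.

Consider the variety of pairs $(\xx,W)$ with $W\ne0$. By \eqref{eq:gamma}, the quantities $\|W\|$, $\|W\|^*$, $H$ and $\sigma$ are built from the absolute values of finitely many regular functions by products, rational powers, maxima and minima. These functions are the differences of points of $\Omega$, the Taylor coefficients of $W$ and of the $G^{[j]}$ at these points, and the $\Lambda_W(1_J)$. All four quantities are positive; for $\|W\|^*$ this holds because $\deg W<N$.

Partition the variety into finitely many affine pieces, on each of which every one of these functions is either zero or a unit. On the cones attached to a piece, the functions
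\[y_1=\min\big(\log H,\ \log(\|W\|/\|W\|^*)\big),\qquad y_2=-\log\sigma\ge0\]
are continuous, homogeneous and piecewise linear. After a subdivision they are linear on each cone. By the case already proved, $y_1\le0$ wherever $y_2=0$. So for some $L$ we have $y_1\le Ly_2$ on the finitely many generators of the cones, and hence everywhere. This is the assertion of the theorem.
\end{proof}

\subsection*{Moving the roots.}
Let $I$ be either empty, or the set of roots in an inner node whose roots all have the same colour. Regard $\xi\in K^N$ as a function on $\Omega$ that vanishes on $S$, and put
\[\|\xi\|=\max_{b\ne b^*\in\Omega}\frac{|\xi_b-\xi_{b^*}|}{|b-b^*|}.\]
Define $\|\xi\|_I$ in the same way, except that the denominator is $\sep(I)$ when $b,b^*\in I$. Suppose that $\|\xi\|_I<1$, and move each $a_i$ to $a_i+\xi_i$. This preserves all distances in $\Omega$, apart from those within $I$. It also keeps each root in its maximal disc, so colours before and after the move can be compared.

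The norm $\|W\|$ is a maximum of absolute values of finitely many linear forms. It therefore has an orthonormal basis $W_0,\dots,W_{N-n}$ with $\deg W_j=j$. Let $c_*$ be the leading coefficient of $W_{N-n}$.

\begin{lemma}\label{lem:equations}
Suppose that $H>1$. There are analytic functions $E_0,\dots,E_{N-n}$ on $\{\|\xi\|_I<1\}$, with $|E_j|\le1$ and $dE_j(0)=-\Lambda_{W_j}$, that have the following property. Suppose that the $a_i+\xi_i$ are distinct. Then there is a point $(\hat h,a+\xi)$ of $X$ with the same colours as $\xx$ if and only if $E_j(\xi)=0$ for all $j<N-n$. In that case $E_{N-n}(\xi)=c_*\hat h_{n-1}$.
\end{lemma}

\begin{proof}
For each zero $z$ of $W_j$ choose a nearest point $b\in\Omega$. Let $W_j^\xi$ be obtained from $W_j$ by moving each $z$ to $z+\xi_b$, keeping the leading coefficient. Put $G^\xi=\prod_i(t-a_i-\xi_i)$ and
\[E_j(\xi)=\sum_i\frac{\alpha_iW_j^\xi}{(G^\xi)'}(a_i+\xi_i).\]
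The terms with $a_i\in I$ add up to a divided difference of a single analytic function. So $E_j$ is analytic on the whole ball.

Let $\hat h$ be the polynomial of degree less than $N$ that agrees with $\alpha_i$ at $a_i+\xi_i$ for all $i$. The required point exists exactly when $\deg\hat h<n$, since $G_{\hat h}$ is then monic of degree $N$ and vanishes at the $a_i+\xi_i$. By Lagrange's formula, $E_j(\xi)$ is the coefficient of $t^{N-1}$ in $\hat hW_j^\xi$ whenever this product has degree less than $N$. If $\deg\hat h\ge n$, then $E_j(\xi)\neq0$ for $j=N-1-\deg\hat h$. If $\deg\hat h<n$, the $E_j$ take the stated values.

By the same formula, replacing $\alpha_i$ by $\alpha_i-h$ changes $E_j$ by a constant. As $\alpha_i-h$ vanishes at $a_i$, we obtain $dE_j(0)=-\Lambda_{W_j}$.

Finally, \eqref{eq:telescope} gives
\[E_j(\xi)=\sum_D\Res_{D^\xi}\big(\beta_DW_j^\xi/G^\xi\big),\]
where $D^\xi=D+\xi_i$ for any $a_i\in D$. Here we omit the branches that lie inside the node of $I$, since $\beta_D=0$ for them. Let $D$ be one of the remaining branches, belonging to a node $w$, and let $a_i\in D$. For $z$ and $b$ as above,
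\[|\xi_b-\xi_i|<\max(r_w,|b-a_i|)\le\max(r_w,|z-a_i|).\]
Hence $|W_j^\xi|_{D^\xi}=|W_j|_w$, and similarly $|G^\xi|_{D^\xi}=|G|_w$. By \eqref{eq:res} and \eqref{eq:telescope} we conclude that $|E_j(\xi)|\le\|W_j\|=1$.
\end{proof}

Write $\xi=\eta+\zeta$, where $\eta$ is constant on $I$, and $\zeta$ is supported on $I$ and vanishes at one chosen point of $I$. If $I$ is empty, then $\zeta=0$ and we read $\sigma_I$ as $0$. Note that $\|\eta\|_I=\|\eta\|$. Put $E=(E_0,\dots,E_{N-n})$.

\begin{lemma}\label{lem:straight}
Suppose that $H>\sigma^{-L}$, $0<\rho<\sigma^L$ and $\sigma_I\le\rho^2$. Then the polydisc $\{\|\eta\|\le\rho,\ \|\zeta\|_I\le\sigma_I\}$ has an automorphism $(\eta,\zeta)\mapsto(\eta^*,\zeta)$ such that $E-E(0)=A\eta^*$. Here $A$ is a linear map that has a right inverse of norm at most $\sigma^{-L}$.
\end{lemma}

\begin{proof}
Let $A$ be the restriction of $dE(0)$ to the vectors $\eta$, and let $\|W\|=1$. Since $\|1_J\|=1/\sep(J)$, Theorem \ref{thm:trans} gives $\xi$ with $\|\xi\|\le1$ and $|\Lambda_W(\xi)|\ge\sigma^L$. Its components satisfy $\|\eta\|\le1$ and $\|\zeta\|_I\le\sigma_I$. Since $|E_j|\le1$, we have $|\Lambda_W(\zeta)|\le\sigma_I<\sigma^L$, and so $|\Lambda_W(\eta)|\ge\sigma^L$.

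Thus the transpose of $A$ is bounded below by $\sigma^L$. By the theory of elementary divisors, $A$ has a right inverse $\Theta$ of norm at most $\sigma^{-L}$. Write $E-E(0)=A\eta+\mathcal N(\eta,\zeta)$. On the polydisc we have $|\mathcal N|\le\max(\rho^2,\sigma_I)=\rho^2$, so $\|\Theta\mathcal N\|<\rho$. Hence $\eta^*=\eta+\Theta\mathcal N$ defines an automorphism, because its reduction is the identity.
\end{proof}

\section{Vanishing of cohomology: proof of Proposition \ref{prop:vanishing}}\label{sec:vanishing}
We keep the assumptions of Section \ref{sec:trans} until the final proof. Fix a valued field $K$, and let $X^{\rm an}$ be the Berkovich space of $X_K$. Unless another sheaf is indicated, cohomology is \'etale cohomology with coefficients in $\F_\ell$. We use the formalism of \cite{Ber93} and the following facts.
\begin{enumerate}
\item[(F1)] $X$ and $X^{\rm an}$ have the same compactly supported cohomology, with coefficients in any locally constant constructible sheaf of $\F_\ell$-vector spaces \cite[\S7.1]{Ber93}.
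\item[(F2)] For a morphism of affinoids, the stalks of the higher direct images are the cohomology groups of the geometric fibres \cite[\S5.3]{Ber93}.
\item[(F3)] If $Y$ is a smooth affine scheme over the valuation ring, the generic fibre of its formal completion has the cohomology of the special fibre. This identification is functorial in the formal scheme \cite[\S5]{Ber94}. In particular, a closed polydisc has the cohomology of a point.
\item[(F4)] An affinoid of dimension at most $n$ has no cohomology above degree $n$ (Bhatt and Mathew \cite[Theorem 7.3]{BM}, together with \cite[Corollary 3.2.3]{Huber}).
\item[(F5)] For $2\le k<\ell$, the sign character of $\Sym_k$ does not occur in the cohomology of the space $\mathrm{Conf}_k$ of $k$ distinct ordered points of $\A^1$ modulo translation \cite{LS,Lehrer}.
\end{enumerate}

The logarithms of the distances between points of $\Omega$ define a continuous map from $X^{\rm an}$ to a Euclidean space. This map is proper, since the coefficients of $h$ are bounded by $H$. Its fibres $X_\tau$ are affinoids. The tree of nodes is constant on each fibre, and so are $H$, the $\sigma_J$, and $|\Delta|$, where $\Delta=\disc G$.

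Put $\sigma_0=\min(\sigma,1/2)$. For an integer $M\ge1$ define the closed sets
\[V_0=\{H\sigma_0^{M}\le1\},\qquad\qquad V_1=\{H\sigma_0^{M}\le|\Delta|\}.\]
Both are $\Sym_N$-stable unions of fibres. The next lemma holds for every $M$. This is why the size of $L$ in Theorem \ref{thm:trans} does not matter.

\begin{lemma}\label{lem:convex}
The sets $V_0$, $V_1$ and $V_0\cap V_1$ have no compactly supported cohomology above degree $n+2N/p$. The same holds for their preimages in any finite \'etale cover of $X$.
\end{lemma}

\begin{proof}
Let $Y$ be an affine variety over $K$ of dimension at most $n$. Let $\varphi$ be a morphism with finite fibres from $Y$ to an affine space, and let $V\subset Y^{\rm an}$ be the preimage of the closed unit polydisc. We first show that
\begin{equation}\label{eq:affinoid}
H_c^i(V)=0\qquad(i>n).
\end{equation}
By Zariski's main theorem, $Y$ is a dense open subset of a variety $\overline Y$ to which $\varphi$ extends as a finite morphism. The preimage $\overline V$ of the polydisc in $\overline Y^{\rm an}$ is an affinoid of dimension at most $n$, and $\overline V\setminus V$ is an affinoid of dimension less than $n$. So \eqref{eq:affinoid} follows from (F4) and the long exact sequence.

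Let $J$ run over the nonempty sets of indices whose size is divisible by $p$, together with an extra symbol $*$ for which we put $\sigma_*=1/2$. For $j=0,1$ define
\[V_{j,J}=\{\sigma_J\le1/2,\ \ H\sigma_J^M\le|\Delta|^j\}.\]
Since $\sigma_0=\min_J\sigma_J$, we have
\[V_j=\bigcup_JV_{j,J},\qquad\qquad V_0\cap V_1=\bigcup_J(V_{0,J}\cap V_{1,J}).\]
Each $\sigma_J$ is the maximum of the absolute values of finitely many units $u$ on $X_K$. Also, $H$ is the maximum of the absolute values of the products $\prod_{i\in A}a_i$ over all sets $A$ of indices. So $V_{j,J}$ is defined by requiring finitely many regular functions to have absolute value at most $1$. These functions include $u^M\Delta^{-j}$ and all the $a_iu^M\Delta^{-j}$. Their ratios determine the $a_i$, and hence determine $h$ up to $d$ choices. Therefore \eqref{eq:affinoid} applies to every intersection of sets $V_{j,J}$, and to its preimage in a finite \'etale cover.

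At a given point, the sets $J\neq*$ with $\sigma_J\le1/2$ are pairwise nested or disjoint. In such a family of sets, all of size divisible by $p$, a member of size $kp$ contains at most $2k-1$ members, by induction on $k$. So the family has at most $2N/p$ members. Thus in each of our three closed covers at most $1+2N/p$ sets have a common point. The lemma now follows from the Mayer--Vietoris spectral sequence.
\end{proof}

We turn to the fibres outside $V_0\cup V_1$. Put
\[\theta(a)=|c(a)\delta(a)^d|\,\langle a\rangle^{-2d^2e-\deg B}.\]
We have $\theta\le1$, since $\deg(c\,\delta^d)\le2d^2e$. By (A2), $\theta(a)$ depends only on the distances from $a$ to the points of $S$. Call an inner node $w$ \emph{deep} if $|G|_w<\theta(a)$ for $a\in w$. This property depends only on the fibre $X_\tau$.

\begin{lemma}\label{lem:deep}
Suppose that $H>1$.
\begin{enumerate}
\item All the roots in a deep node have the same colour.
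\item Suppose that $\vartheta\le0$, and that the set $I$ of roots in each deep node has $\sigma_I\ge\sigma^{2L}$. Then $|\Delta|\ge\sigma^{2LN^3}H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that an inner node $w$ contains roots of two colours $\alpha\ne\alpha^*$, and let $a\in w$. Let $y_1,\dots,y_d$ be the roots of $P(a,x)$, where $y_1$ and $y_2$ correspond to $\alpha$ and $\alpha^*$. Since $F_d=cQ^d/B$, Lemma \ref{lem:colours}(1) gives
\[|G|_w\ge|F_d(a)|\,\gamma_w^d\ge|F_d(a)|\,|\alpha(a)-\alpha^*(a)|^d=|c(a)/B(a)|\,|y_1-y_2|^d.\]
By Gauss's lemma, $|c(a)|\prod_i\langle y_i\rangle\le\langle a\rangle^e$. In the product formula for the discriminant we bound all factors but one by $|y_i-y_j|\le\langle y_i\rangle\langle y_j\rangle$. This yields $|\delta(a)|\le\langle a\rangle^{(2d-2)e}|y_1-y_2|$. Hence $|G|_w\ge\theta(a)$, which proves (1).

For (2), let $w_i$ be the smallest node containing $a_i$. Then
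\[|G'(a_i)|=|G|_{w_i}/r_{w_i}\ge|G|_{w_i}/\dist(a_i,S).\]
Pass from $w_i$ to successive parents, and let $w$ be the first node that is not deep. Then $|G|_w\ge\theta(a_i)$; if $w$ is outer, this holds because $|G|_w\ge|G(s)|=1$. There are at most $N$ steps. Each multiplies the radius by at most $\sigma^{-2L}$, and hence multiplies $|G|$ by at most $\sigma^{-2LN}$. So $|G|_{w_i}\ge\sigma^{2LN^2}\theta(a_i)$.

For every $a$ we have $\prod_{s\in S}|a-s|=\dist(a,S)\langle a\rangle^{|S|-1}$. Therefore \eqref{eq:product} gives
\[\prod_i\dist(a_i,S)=H^{1-|S|},\qquad\qquad\prod_i\theta(a_i)=H^{-2d^2e-\deg B}.\]
Multiplying over $i$, we obtain $|\Delta|\ge\sigma^{2LN^3}H^{1-\vartheta}$.
\end{proof}

\begin{lemma}\label{lem:fibre}
Suppose that on $X_\tau$ we have $H>\sigma^{-L}$, and that the set $I$ of roots in some deep node has $\sigma_I<\sigma^{2L}$. Let $I_0\subset I$ be the set of roots in a minimal node. Then the group $\Gamma$ of permutations of $I_0$ preserves $X_\tau$, and its sign character does not occur in $H^*(X_\tau)$.
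\end{lemma}

\begin{proof}
The points of $I_0$ are mutually equidistant, and each other point of $\Omega$ is equidistant from all of them. So $\Gamma$ preserves $X_\tau$. Put $\rho=\sigma_I^{1/2}$. The norm $\|\cdot\|_I$ depends only on $\tau$, so the affinoid
\[Z=\{(\xx,\hat\xx)\in X_\tau\times X_\tau:\ \|\hat a-a\|_I\le\rho\}\]
is an equivalence relation on $X_\tau$. Let $p_1,p_2$ be its projections. Since $\sigma_I\le\rho$, the group $\Gamma$ acts on $Z$ through the second factor. The map $p_2$ is equivariant and has the diagonal as a section. Hence $H^*(X_\tau)$ is a subrepresentation of $H^*(Z)$.

The map $p_1$ is $\Gamma$-invariant. By (F2) and the Leray spectral sequence, it suffices to show that the sign character does not occur in the cohomology of its geometric fibres. We may compute these over valued fields.

Such a fibre is a disjoint union of pieces, according to the colours of the roots of $\hat\xx$. Each piece is $\Gamma$-stable, by Lemma \ref{lem:deep}(1). As $Z$ is an equivalence relation, we may take the base point $\xx$ inside the piece under study. Lemmas \ref{lem:equations} and \ref{lem:straight} then identify the piece with the product of the closed polydisc
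\[\{\|\eta^*\|\le\rho,\ \ (A\eta^*)_j=0\text{ for }j<N-n\}\]
and the affinoid
\[Y=\{(b_i)_{i\in I}\text{ modulo translation}:\ |b_i-b_j|=|a_i-a_j|\}.\]
The projection to $Y$ is $\Gamma$-equivariant, and it induces an isomorphism on cohomology.

For each node $v$ inside the node of $I$, including that node itself, choose one index in each of its $k_v$ branches. Take the differences of the corresponding $b_i$, and divide them by a constant of absolute value $r_v$. These coordinates exhibit $Y$ as the generic fibre of the formal completion of $\prod_v\mathrm{Conf}_{k_v}$. On the special fibre, $\Gamma$ acts in the natural way on the factor $\mathrm{Conf}_{|I_0|}$ and trivially on the other factors. We conclude by (F3), (F5) and the K\"unneth formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
For $n\le1$ the claim follows from vanishing above degree $2n$. We assume that $n\ge2$.

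Suppose first that $\vartheta\le0$, so that $|S|\ge2$. Take $M=2LN^3$, and let $O$ be the complement of $V_0\cup V_1$ in $X^{\rm an}$. On a fibre $X_\tau\subset O$ we have $H>\sigma^{-L}$ and $|\Delta|<\sigma^{M}H$. By Lemma \ref{lem:deep}(2), Lemma \ref{lem:fibre} applies. So the cohomology of the $\Sym_N$-orbit of $X_\tau$ has no sign part.

These orbits are the fibres of a proper $\Sym_N$-invariant map from $O$ to a locally compact space. The Leray spectral sequence gives $H^*_c(O)^{\sgn}=0$. By (F1) it follows that
\[H^i_c(X)^{\sgn}=H^i_c(V_0\cup V_1)^{\sgn}.\]
The right-hand side vanishes for $i>n+2N/p+1$, by Lemma \ref{lem:convex} and the Mayer--Vietoris sequence.

For $\vartheta>0$ we use induction on $n$. We have $H_c^*(X)^{\sgn}=H_c^*(U,\CL_\chi(\Delta))$, where $U\subset\A^n$ is the set of $h$ for which $G_h$ is squarefree. Choose $s\in\kk\setminus S$, and split $U$ into two parts according to whether $G_h(s)$ vanishes.

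The part where $G_h(s)\ne0$ maps to $\A^1$ by $h\mapsto h(s)$. Each fibre comes from an admissible family with data $Q(t-s)$, $B$ and $n-1$. For this family $\vartheta$ has decreased by one.

On the part where $G_h(s)=0$, the value $h(s)$ lies in a finite set. So this part maps to a finite union of lines by $h\mapsto(h(s),h'(s))$. On a nonempty fibre, $G_h'(s)$ is a nonzero constant, and $\disc G_h$ is a constant multiple of $\disc(G_h/(t-s))$. Such a fibre therefore comes from an admissible family with data $Q(t-s)^2$, $B(t-s)$ and $n-2$. For this family $\vartheta$ is unchanged.

In both cases, by induction, the fibres have no cohomology above degree $n+2N/p+\vartheta-1$. A base of dimension one adds at most $2$ to this degree. This completes the proof.
\end{proof}

\section{Prime values: proofs of Corollary \ref{cor:twin} and Theorem \ref{thm:primes}}\label{sec:primes}
\begin{proof}[Proof of Corollary \ref{cor:twin} assuming Theorem \ref{thm:primes}]
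We insert the asymptotic formula of \cite[Theorem 1.1]{SS1} for $\pi_P(m)$. When $n\ge3\eps m$, the error term in Theorem \ref{thm:primes} is $O(mq^{n-\eps m/2})=o(q^n/m^2)$.
\end{proof}

To prove Theorem \ref{thm:primes}, we show that an additive twist by the top coefficient of $h$ can take the place of the sign character.

\begin{proposition}\label{prop:twist}
Suppose that $p>d$, and consider an admissible family with $n\ge1$ and $|S|\ge2$. If $\lambda\ne0$, then $H^i_c(X,\CL_\lambda)=0$ for $i>n+2N/p$.
\end{proposition}

\begin{proof}
Take $M=(2L+1)N$. The sheaf $\CL_\lambda$ is a summand of the direct image of the constant sheaf on an Artin--Schreier cover. So Lemma \ref{lem:convex} gives the required vanishing on $V_0$. As in Section \ref{sec:vanishing}, it is enough to prove that $H^*(X_\tau,\CL_\lambda)=0$ for each fibre outside $V_0$. On such a fibre $H>\sigma^{-L}$, and
\[R:=\max_i|a_i|\ge H^{1/N}>2\sigma^{-2L}.\]
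The largest node $w$ has radius $R$. By Lemma \ref{lem:colours}(2) and \eqref{eq:puiseux} we have $\gamma_w\ge R^n$. Hence
\[1=\|W_{N-n}\|\ge R\cdot R^n\cdot|c_*|R^{N-n}/R^N=R\,|c_*|.\]

Define $Z$ as in the proof of Lemma \ref{lem:fibre}, now with $I$ empty and $\rho=\sigma^L/2$. Then $H^*(X_\tau,\CL_\lambda)$ injects into $H^*(Z,p_2^*\CL_\lambda)$. By Lemmas \ref{lem:equations} and \ref{lem:straight}, each piece of a geometric fibre of $p_1$ is a closed polydisc
\[\{\|\eta^*\|\le\rho,\ \ (A\eta^*)_j=0\text{ for }j<N-n\}.\]
On this polydisc $\hat h_{n-1}=h_{n-1}+c_*^{-1}(A\eta^*)_{N-n}$. Using the right inverse of $A$, we see that the linear form $c_*^{-1}(A\eta^*)_{N-n}$ has supremum at least $R\sigma^L\rho>1$.

So in suitable coordinates the sheaf is $\CL_\psi(bz)$, where $z$ is a coordinate on a closed unit polydisc and $|b|>1$. The cover $y^p-y=bz$ of this polydisc is again a closed polydisc, with $|y|\le|b|^{1/p}$. By (F3), the nontrivial characters of its Galois group do not occur in its cohomology. Thus $p_2^*\CL_\lambda$ has no cohomology on the fibres of $p_1$, and (F2) gives $H^*(Z,p_2^*\CL_\lambda)=0$.
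\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
Fix a squarefree $Q\in\F_q[t]$ of degree at least $2$ that vanishes at every root of $c\,\delta$. We may assume that $m$ is large and that $n\ge\deg Q$, since otherwise the claim is trivial. We count separately in each residue class modulo $Q$, represented by $f_1$ with $\deg(f_1-f_0)<\deg Q$. Classes with $\gcd(Q,P(f_1))\ne1$ contribute nothing.

For the other classes, $(f_1,Q,1,\nu)$ is admissible for $0\le\nu\le m-\deg Q$. Let $\pi(\nu)$ be the number of $h$ with $\deg h<\nu$ such that all the $P_j(f_1+Qh)$ are irreducible. These polynomials have fixed degrees $N_j\asymp m$, and their common factors have bounded degree. So they are all irreducible exactly when $G_h$ is squarefree with $r$ prime factors. A squarefree $G_h$ never has fewer than $r$. The indicator of this event is therefore
\[\frac{\mu^2(G_h)}{r!\,N_1\cdots N_r}\sum_{C\mid G_h}\mu(C)(N-\deg C)^r,\]
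where $C$ is monic. Indeed, the sum is an iterated difference of the function $y^r$, with one difference for each prime factor of $G_h$.

By Proposition \ref{prop:twist}, Lemma \ref{lem:bound} and \eqref{eq:loss}, we have $T(j,\lambda)\ll q^{\nu/2+\eps m}$ for $\nu\ge1$, all $j$ and all $\lambda\ne0$. Detecting the condition $h_{\nu-1}=0$ by additive characters, we find that
\[q\,\pi(\nu-1)-\pi(\nu)=\sum_{\lambda\ne0}\sum_{j=0}^N\frac{(N-j)^r}{r!\,N_1\cdots N_r}\,T(j,\lambda)\ll m\,q^{\nu/2+\eps m}.\]
We divide by $q^\nu$ and sum over $n-\deg Q<\nu\le m-\deg Q$. This gives
\[\pi(n-\deg Q)=q^{n-m}\pi(m-\deg Q)+O\big(m\,q^{n/2+\eps m}\big).\]
Summing over the classes modulo $Q$ proves the theorem.
\end{proof}

\end{document}
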